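\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Ol}{\mathcal O}
\newcommand{\B}{\mathfrak B}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Hess}{\operatorname{Hess}}
\begin{document}

\title{Persistence of most full-dimensional tori, of any size,\\ of the defocusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We prove that most solutions of a small analytic, translation invariant, Hamiltonian perturbation of the defocusing NLS equation on the circle are almost periodic and fill invariant tori of full dimension. Here ``most'' refers to a fixed Gaussian measure of finite Sobolev regularity. The solutions need not be small, and the equation has no external parameters.
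\end{abstract}

\section{Introduction}
Consider the perturbed defocusing non-linear Schr\"odinger (dNLS) equation
\begin{equation}\label{nls}
i\partial_tu=-\partial_x^2u+2|u|^2u+\varepsilon\,\partial_{\bar u}F(u,\bar u)
\end{equation}
on $\mathbb T=\R/2\pi\Z$, where $F$ is a real valued, real analytic function on $\C=\R^2$ and $\varepsilon\in\R$. We identify $u=\sum u_ne^{inx}$ with the sequence $(u_n)_{n\in\Z}$ and put $\jp n=(1+n^2)^{1/2}$. Then \eqref{nls} reads $i\dot u_n=\partial_{\bar u_n}(H_{\rm NLS}+\varepsilon P)$, with
\[
H_{\rm NLS}=\sum n^2|u_n|^2+P_4,\qquad P_4=\frac1{2\pi}\int_{\mathbb T}|u|^4dx,\qquad P=\frac1{2\pi}\int_{\mathbb T}F(u,\bar u)\,dx .
\]
For $\varepsilon=0$ the equation is solved by the {\em non-linear Fourier transform}, or {\em Birkhoff map}, $z=\Phi(u)$ of \cite{GK}. The actions $I_n=|z_n|^2$ are conserved, so the phase space is a union of invariant tori. On a typical torus all actions are positive. We ask whether these tori survive when $\varepsilon\ne0$.

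Let $\mu_s$ be the law of $\sum\jp n^{-s}g_ne^{inx}$, where the $g_n$ are independent standard complex Gaussians. It is carried by $H^{s-1}\setminus H^s$ and charges every non-empty open subset of $H^{s-1}$.

\begin{thm}\label{main}
There is an absolute constant $s_0$ with the following property. For any integer $s\ge s_0$, any $F$ and any $\eta>0$ there exist $\Gamma,\varepsilon_0>0$ such that for $0<|\varepsilon|\le\varepsilon_0$ one can find a compact union $Y\subset H^{s-1}$ of tori $\{|z_n|^2=I_n\ \forall n\}$, a continuous injective map $\Psi_\varepsilon:Y\to H^{s-1}$, and real frequencies $\omega_n(I)$, satisfying:
\begin{itemize}
\item[(i)] $\mu_s(\Psi_\varepsilon(Y))\ge1-\eta$.
\item[(ii)] For any $z\in Y$, the curve $t\mapsto\Psi_\varepsilon\big((e^{-i\omega_nt}z_n)_{n\in\Z}\big)$ is a global solution of \eqref{nls}.
\item[(iii)] For any $z\in Y$ the $\omega_n$ are rationally independent, and
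\begin{equation}\label{box}
\Gamma^{-1}\jp n^{-s-1}\le|z_n|\le a_n:=\Gamma\jp n^{-s}\log(1+\jp n)\qquad\forall n\in\Z .
\end{equation}
\item[(iv)] For any $z\in Y$ and $n\in\Z$, $\big||\Phi(\Psi_\varepsilon(z))_n|-|z_n|\big|\le|\varepsilon|^{1/50}a_n$.
\end{itemize}
\end{thm}
\noindent Theorem \ref{main} has the following two consequences.

\begin{cor}\label{cor1}
Let $u(0)$ have law $\mu_s$, with $s\ge s_0$ an integer. With probability tending to $1$ as $\varepsilon\to0$, the solution of \eqref{nls} is global, is almost periodic in $H^{s-1}$, and is dense in an invariant torus homeomorphic to $\mathbb T^\Z$. The same is true conditionally on any non-empty open subset of $H^{s-1}$.
\end{cor}
\begin{cor}\label{cor2}
For the solutions in Theorem \ref{main}, the dNLS actions satisfy
\[
\big|I_n(u(t))-I_n(u(0))\big|\le8|\varepsilon|^{1/50}a_n^2\qquad\forall t\in\R,\ n\in\Z .
\]
\end{cor}
\noindent No sign or growth condition is imposed on $F$, and \eqref{nls} need not conserve mass. On the other hand, the constant $s_0$ given by the proof is very large, and perturbations depending explicitly on $x$ are not covered.

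\medskip\noindent{\em Method of proof:}
In Section 2 we prove a second order version of the semi-linearity of $\Phi$ (Theorem \ref{second}). It implies a twist condition on $\ell^2$ for almost every torus. In Section 3 we run a KAM iteration of Arnold's type on nested cells in action space. With polynomially decaying actions, a Diophantine condition would cost a fixed amount of regularity at every step. So we impose none. Resonant terms are kept, and Hamiltonians are measured in an $\ell^\theta$ quasi-norm with $\theta<1$. A given term is resonant on a small fraction of the subcells only, so on most subcells the resonant part is very small in this quasi-norm. In Section 4 we pass to the limit and estimate the measure of the set of initial data.

\medskip\noindent{\em Related work:}
Finite-dimensional tori of arbitrary size persist under perturbations of KdV \cite{Ku,KP} and of dNLS \cite{BKM}. These tori form a null set. The fate of full-dimensional tori with polynomially decaying actions is Problem 7.1 in Kuksin's survey \cite{Ku04}. For NLS with a random convolution potential, Bourgain \cite{Bo} constructed small full-dimensional tori with Gevrey decay. Slower decay was reached in \cite{Co}, and sets of asymptotically full measure of Gevrey solutions were found in \cite{BCGP}. The question of polynomial decay is studied in the recent preprint \cite{TL}. Without external parameters, Bernier, Gr\'ebert and Robert \cite{BGR} constructed infinite-dimensional tori on sparse sets of modes, near small finite-dimensional tori, and singled out typicality as the main goal. Bernier and Procesi \cite{BP} then obtained full-dimensional tori. For typical small data, stability over long finite times is proved in \cite{BFG}. To our knowledge, none of these works gives infinite-dimensional tori of arbitrary size, or a set of positive Gaussian measure of almost periodic solutions of a parameter-free equation.

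Our starting point is the semi-linearity theorem of Kappeler, Schaad and Topalov \cite{KST}. The idea that smoothing modulo the mass is the key to the twist condition appears in \cite{BGR}. Coefficient norms adapted to conservation of momentum go back to \cite{Bo}. The use of a small power $\theta$ is inspired by the fractional moment method \cite{AM}.

\section{Birkhoff map}
In this section we recall the properties of $\Phi$ that we need, prove the second order estimates, and deduce the twist condition. The first theorem collects known results, after rescaling the circle and normalizing signs and indices.

\begin{thm}\label{known}
\begin{itemize}
\item[(B1)] {\rm\cite{GK}} For any integer $k\ge0$, $\Phi$ is a real analytic symplectic diffeomorphism of $H^k$, with $\Phi(0)=0$ and $d_0\Phi={\rm id}$. On $H^1$, $H_{\rm NLS}\circ\Phi^{-1}$ is a function $N$ of the actions. Mass and momentum equal $\sum I_n$ and $\sum nI_n$.
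\item[(B2)] {\rm\cite{KST}} For any integer $k\ge1$, $\Phi-{\rm id}:H^k\to H^{k+1}$ is real analytic.
\item[(B3)] {\rm\cite{Mo}, see also \cite[Section 1]{KM}} For $2\le p<\infty$, $\Phi$ extends to an injective real analytic map $\ell^p\to\ell^p$ which is a local diffeomorphism at every point.
\end{itemize}
\end{thm}
\noindent By (B1), $\Phi$ commutes with multiplication by $e^{i\vartheta}$ and with the translations $T_xz=(e^{inx}z_n)_n$.

\begin{lem}\label{ramer}
For any integer $s\ge2$, the image of $\mu_s$ under $\Phi$ is equivalent to $\mu_s$.
\end{lem}
\begin{proof}
By Ramer's theorem \cite{Ra}, a homeomorphism ${\rm id}+A$ preserves the class of a Gaussian measure under the following conditions: $A$ is a $C^1$ map into the Cameron--Martin space, the restriction of $dA$ to that space is Hilbert--Schmidt and continuous in the Hilbert--Schmidt norm, and ${\rm id}+dA$ is invertible on it. Here the Cameron--Martin space is $H^s$, and the inclusion $H^s\subset H^{s-1}$ is Hilbert--Schmidt. So the conditions follow from (B1) and from (B2) with $k=s-1$.
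\end{proof}

We complexify by regarding $z_n^+=z_n$ and $z_n^-=\bar z_n$ as independent variables in $\ell^p_c=\ell^p(\Z\times\{\pm\})$, with basis $e_n^\pm$. Put
\[
\partial_n^\pm=\partial/\partial z_n^\pm,\qquad D_n=\partial_n^+\partial_n^-,\qquad\partial_n=\partial/\partial I_n .
\]
The {\em harmonic} of a monomial is the vector $K$ with $K_n=\deg_{z_n^+}-\deg_{z_n^-}$. Its {\em momentum} is $\sum nK_n$ and its {\em energy} is $e(K)=\sum n^2K_n$.

Let $B$ be a bounded bilinear form on $\ell^6_c$. Averaging $B(\sum\sqrt{x_n}e^{i\vartheta_n}e_n^+,\sum\sqrt{x_n}e^{-i\vartheta_n}e_n^-)$ over the phases gives
\begin{equation}\label{pol}
\Big|\sum x_nB(e_n^+,e_n^-)\Big|\le\|B\|\,|x|_{\ell^3}.
\end{equation}
The map $\Phi^{-1}$ is odd, and its cubic Taylor term at $0$ is a Hamiltonian vector field. The average of this field under the rotations of all modes is $(-iz_n\sum_m\gamma_{nm}I_m)_n$, with $\gamma$ real and symmetric. By (B3) and \eqref{pol}, $\gamma$ is bounded from $\ell^3$ to $\ell^\infty$. So $z\mapsto(z_n\exp(i\sum_m\gamma_{nm}I_m))_n$ is symplectic, is analytic on $\ell^6$ and on $H^k$, and preserves the actions and $\mu_s$. Let $U$ be $\Phi^{-1}$ precomposed with this map. Then
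\begin{equation}\label{norm}
\text{the $n$th component of the cubic term of $U$ contains no monomial }z_nI_m .
\end{equation}

For a finitely supported sequence put $|x|_X^2=|\sum x_n|^2+\sum|x_n|^2$. The completion is $X=\C\oplus\ell^2$, and $X^*$ consists of the sequences ``constant $+\ \ell^2$''. Let $\B$ be the space of bounded bilinear forms on $X$. These are the matrices $c+y_m+y'_n+T_{mn}$ with $y,y'\in\ell^2$ and $T$ bounded on $\ell^2$. Let $\B_0$ be the closed subspace where $T$ is a multiple of the identity plus a compact operator. We use three elementary facts.
\begin{itemize}
\item[(M1)] $X^*$, $\B$ and $\B_0$ are algebras under entrywise multiplication, by Schur's inequality for entrywise products of operators.
\item[(M2)] If $\sup_n|(A_{mn})_m|_{X^*}\le1$ and $y\in\ell^2$, then $(A_{mn}y_n)$ lies in $\B_0$, with norm at most $C|y|_{\ell^2}$. Indeed it is an $\ell^2$ sequence in $n$ plus a Hilbert--Schmidt matrix.
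\item[(M3)] Deleting a row, a column or the diagonal is a bounded operation on $\B$ and on $\B_0$.
\end{itemize}

For a Banach space $E$, let $\Ol(E)$ be the space of $E$-valued maps that are holomorphic in a neighborhood in $\ell^1_c$ of the real subspace. The torus through a real point $z^*$ is compact, so $G\in\Ol(E)$ is bounded on a uniform neighborhood of it. Choose a finite set $\Lambda$ of modes with $z_n^*\ne0$, so large that $\sum_{n\notin\Lambda}|z_n^*|$ is much smaller than the radius of this neighborhood. Use action-angle variables $(I,\vartheta)$ for the modes in $\Lambda$, and denote the other variables by $\zeta$. Cauchy's estimates and polarization give
\begin{equation}\label{exp}
G=\sum_{k\in\Z^\Lambda}\sum_{q\ge0}\sum_{\alpha}G_{k,\alpha}(I)e^{ik\cdot\vartheta}\zeta_\alpha,\qquad\|G_{k,\alpha}(I)\|\le Ce^{-\sigma|k|}\varrho^{-q}.
\end{equation}
Here $\alpha$ runs over $q$-tuples of indices $(n,\pm)$, $\zeta_\alpha$ is the corresponding product, $G_{k,\alpha}$ is symmetric in $\alpha$, $|k|=|k|_{\ell^1}$, and $\varrho>2\sum_{n\notin\Lambda}|z_n^*|$. Conversely, such bounds imply holomorphy near the torus, even with extra polynomial factors in $|k|$ and $q$. So membership in $\Ol(E)$ can be checked coefficientwise.

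\begin{thm}\label{second}
Let $G$ be $P\circ U$ or $\tilde N=N-\sum n^2I_n$. Then
\[
G\in\Ol(\C),\qquad(D_nG)_n\in\Ol(X^*),\qquad(D_mD_nG)_{m,n}\in\Ol(\B_0).
\]
\end{thm}
\noindent The proof uses the following estimate.

\begin{lem}\label{kernel}
For $p,c\in\Z$, let $\lambda(m,n)$ be one of
\[
2(n+p)(m+p)+c,\qquad2(n-p)(m-n)+c,\qquad m^2+n^2+(m+n-p)^2+c .
\]
In the first two cases discard the entries at which the product vanishes. Then the matrix $\jp{\lambda(m,n)}^{-1}$ is Hilbert--Schmidt, and its operator norm on $\ell^2$ is bounded independently of $p$ and $c$.
\end{lem}
\begin{proof}
The first claim is clear. In the third case the sums along rows and columns are uniformly bounded, so Schur's test applies. In the first two cases write $\lambda=2xy+c$ with $x=n\pm p$. For fixed $n$, let $y_0$ be an integer nearest to $-c/2x$. For $y\ne y_0$ we have $|\lambda|\ge|x||y-y_0|$, so these entries form a matrix of bounded Hilbert--Schmidt norm. The remaining matrix has at most one entry in each column. Its rows are bounded in $\ell^2$, because for fixed $m$ the integer $\lambda$ takes each value at most twice. Hence it has bounded norm.
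\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $\varphi(z)$ be the value of $U(z)$ at $x=0$, and let $\bar\varphi$ be the holomorphic extension of its conjugate. Then $U(z)(x)=\varphi(T_xz)$, and $P\circ U$ is the average of $F(\varphi,\bar\varphi)$ over translations.

For $\tilde N$ we use a virial identity. On the vector field of $H_{\rm NLS}$, the Liouville form takes the value $\frac12dH_{\rm NLS}(u)[u]=H_{\rm NLS}+P_4$. The pull-back of this form by $U$ differs from it by an exact form. So the average $\mathcal P$ of $P_4\circ U$ over a torus equals $\sum I_n\partial_nN-N$, first for finitely supported $z$. Hence
\begin{equation}\label{virial}
\tilde N(z)=2\int_0^1t^{-3}\mathcal P(tz)\,dt=2\Big(\sum I_n\Big)^2-\sum I_n^2+O(|z|^6).
\end{equation}
Averaging over rotations commutes with $D_n$. By (M1) and the chain rule, it therefore suffices to prove that $\varphi\in\Ol(\C)$ and that, for all choices of signs,
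\begin{gather}
(\partial_n^\pm\varphi),\ (D_n\varphi)\in\Ol(X^*),\label{one}\\
(\partial_m^\pm\partial_n^\pm\varphi),\ (D_m\partial_n^\pm\varphi),\ (D_mD_n\varphi)\in\Ol(\B_0).\label{two}
\end{gather}
When arguing coefficientwise we may assume $m,n\notin\Lambda$. Finitely many entries do not matter in \eqref{one}, and the finitely many rows and columns omitted in \eqref{two} are derivatives of the sequences in \eqref{one}.

\smallskip\noindent{\em Step 1.} By (B3), $U$ is holomorphic and bounded, with values in $\ell^6_c$, on an $\ell^6_c$-neighborhood of any real torus in $\ell^1$. Since $U$ commutes with translations, a monomial of momentum $l$ occurs only in the component $u_l$. So the coefficients of $\varphi=\sum u_l$ satisfy \eqref{exp}, and $\varphi\in\Ol(\C)$. By \eqref{pol} the same bounds hold for the coefficients of $(D_n\varphi)$ in $\ell^{3/2}\subset\ell^2$. They also hold for those of $(D_mD_n\varphi)$, as operators $\ell^3\to\ell^{3/2}$. Such operators are compact by Pitt's theorem. Thus $(D_n\varphi)\in\Ol(\ell^2)$ and $(D_mD_n\varphi)\in\Ol(\B_0)$.

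\smallskip\noindent{\em Step 2.} By \eqref{virial}, $\tilde N\in\Ol(\C)$. By Cauchy's estimate, $\tilde\omega=(\partial_n\tilde N)\in\Ol(\ell^\infty)$. Let $\mathcal L$ multiply a monomial by its energy minus the square of its momentum. The dNLS equation, written in Birkhoff coordinates, says that
\begin{equation}\label{L}
\mathcal L\varphi=\Xi:=2\varphi^2\bar\varphi-\sum_n\tilde\omega_nY_n\varphi,\qquad Y_n=z_n^+\partial_n^+-z_n^-\partial_n^- .
\end{equation}
As $\Xi\in\Ol(\C)$, a coefficient of $\varphi$ on which $\mathcal L$ has the eigenvalue $\lambda$ satisfies \eqref{exp} with the extra factor $\jp\lambda^{-1}$.

Let $c_n$ and $\bar c_n$ be the averages of $\partial_n^+\varphi$ and $\partial_n^-\bar\varphi$ over translations. Let $o_n$ stand for any of
\[
\partial_n^+\varphi-c_n,\qquad\partial_n^-\varphi,\qquad\partial_n^-\bar\varphi-\bar c_n,\qquad\partial_n^+\bar\varphi .
\]
Fix a monomial of momentum $p$. After multiplication by $z_n^+$, its eigenvalue is $-2pn+{\rm const}$. After multiplication by $z_n^-$, it is a quadratic polynomial in $n$. The monomials with $p=0$ in $\partial_n^+\varphi$ are exactly those of $c_n$. Therefore $(o_n)\in\Ol(\ell^2)$.

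\smallskip\noindent{\em Step 3.} Let $\Omega$ be the symplectic form, normalized by $\Omega(e_n^+,e_n^-)=1$, and let $w\in\ell^1_c$ be a constant vector. We have $\Omega(\partial_n^+U,\partial_n^-U)=1$, and $\Omega(\partial_n^+U,\partial_wU)$ is constant. Applying $\partial_n^-$ to the second relation, we get
\begin{equation}\label{sympl}
c_n\bar c_n=1+Q_n,\qquad c_n\partial_w\bar c_n=Q_n'-\Omega(D_nU,\partial_wU).
\end{equation}
Here $Q_n$ and $Q_n'$ are $x$-averages of sums of products $(o_n\circ T_x)(o_n\circ T_x)$ and $(o_n\circ T_x)\,\partial_w(o_n\circ T_x)$, respectively. By Steps 1 and 2,
\[
\partial_w\bar c_n=\bar c_n(c_n\partial_w\bar c_n)-Q_n\partial_w\bar c_n
\]
belongs to $\Ol(\ell^2)$, boundedly in $w$. Integrating along rays from $\bar c_n(0)=1$ gives $\bar c-1\in\Ol(\ell^2)$, and likewise $c-1\in\Ol(\ell^2)$. This proves \eqref{one}.

\smallskip\noindent{\em Step 4.} Fix a coefficient of $(\partial_m^\pm\partial_n^\pm\varphi)$. Up to sign and transposition, its eigenvalue is one of those in Lemma \ref{kernel}. The discarded entries lie in at most one row and one column, or on the diagonal. On the row and the column we use \eqref{one}, and on the diagonal we use $(D_n\varphi)\in\Ol(\ell^2)$. Thus $(\partial_m^\pm\partial_n^\pm\varphi)\in\Ol(\B_0)$. Each coefficient of $(\partial_m^\pm c_n)$ consists of a single row. So $(\partial_m^\pm c_n)$ and $(\partial_m^\pm o_n)$ belong to $\Ol(\B_0)$ as well.

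Next, \eqref{one} and \eqref{virial} give $(D_m\tilde N)\in\Ol(X^*)$. Hence $(D_m\tilde\omega_n)_m$ is locally bounded in $X^*$, uniformly in $n$. We also have $[D_m,Y_n]=0$, $\partial_m^\pm\tilde\omega_n=O(|z_m^\mp|)$ and $z\in\ell^1_c$. Leibniz's rule then shows that $(D_m\Xi)\in\Ol(X^*)$. The eigenvalue of $\mathcal L$ does not change when a monomial is multiplied by $I_m$. So \eqref{L}, the argument of Step 2, and (M2) yield $(D_mo_n)\in\Ol(\B_0)$.

\smallskip\noindent{\em Step 5.} It remains to treat $D_mc_n$. Apply $D_m$ to the second identity in \eqref{sympl}. By Step 4, $(D_mQ_n')\in\Ol(\B_0)$. Moreover,
\[
D_m\Omega(D_nU,\partial_wU)=\Omega(D_mD_nU,\partial_wU)+\Omega(D_nU,\partial_wD_mU)+\sum_\pm\Omega(\partial_m^\pm D_nU,\partial_w\partial_m^\mp U).
\]
The first term is in $\Ol(\B_0)$ by Step 1. The other terms are Hilbert--Schmidt by Steps 1--3. For the last one, note that $\partial_w$ removes the constant in $\partial_m^+\varphi=1+\ell^2$. On the left side we obtain
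\[
\partial_wD_m\bar c_n+(c_n-1)\partial_wD_m\bar c_n+D_mc_n\,\partial_w\bar c_n+\sum_\pm\partial_m^\pm c_n\,\partial_w\partial_m^\mp\bar c_n .
\]
By Step 1, $(D_mc_n)_m$ and $(D_m\bar c_n)_m$ are locally bounded in $\ell^2$, uniformly in $n$. So the second and third terms are Hilbert--Schmidt. The sum is in $\Ol(\B_0)$ by Step 4. Hence $(\partial_wD_m\bar c_n)\in\Ol(\B_0)$, boundedly in $w$. By \eqref{norm}, $D_m\bar c_n(0)=0$. Integration along rays finishes the proof of \eqref{two}.
\end{proof}

For functions of the actions one can pass from $D_n$ to $\partial_n$.

\begin{lem}\label{actions}
Let $G$ be a holomorphic function of the actions, and let $\sum|I_n|\le Ch$. Suppose that the bounds
\[
|G|\le1,\qquad|(D_nG)|_{X^*}\le h^{-1},\qquad\|(D_mD_nG)\|_\B\le h^{-2}
\]
hold whenever at most four actions are moved from $I$ by at most $h/C$. Then, at $I$, $|(\partial_nG)|_{X^*}\le C'h^{-1}$ and $\|\Hess G\|_\B\le C'h^{-2}$, where $\Hess G=(\partial_m\partial_nG)$. If $(D_mD_nG)\in\B_0$, then $\Hess G\in\B_0$.
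\end{lem}
\begin{proof}
Use Cauchy's estimates and $D_n=\partial_n+I_n\partial_n^2$. For $m\ne n$,
\[
D_mD_nG-\partial_m\partial_nG=I_m\partial_m^2\partial_nG+I_n\partial_n^2D_mG .
\]
This is a sum of rows and columns that are bounded in $X^*$, with summable weights. On the diagonal, $D_n^2G=2\partial_n^2G+O(|I_n|h^{-3})$.
\end{proof}

\begin{cor}\label{twist}
(i) For $\mu_s$-almost every $z$, $\Hess N(z)$ is invertible on $X$.

(ii) Let $\mathcal Z\subset\ell^1$ be a compact set of such points. There is $c_0>0$ such that the following holds for every sufficiently long interval $S\subset\Z$ centered at $0$. Let $z\in\mathcal Z$, and let $K$ be a finitely supported integer vector with
\begin{equation}\label{Kcond}
\sum_{n\notin S}|K_n|\le5,\qquad\Big(\sum K_n,\ K|_S\Big)\ne0 .
\end{equation}
Then there is a real vector $v$, supported in $S$, with $|v|_X=1$ and $v\cdot\Hess N(z)K\ge c_0|K|_X$.
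\end{cor}
\begin{proof}
(i) By Theorem \ref{second} and Lemma \ref{actions}, $\Hess N=g\,{\rm Id}+\mathcal C$ on $X$, with $g$ scalar and $\mathcal C$ compact, both analytic in $z$. By \eqref{virial}, $g\ne0$ and $\Hess N$ is invertible on a ball around $0$ in $\ell^1$. Fix a tail $(z_n)_{|n|>n_0}$ in this ball. By the analytic Fredholm theorem, $\Hess N$ is invertible for Lebesgue-almost every $(z_n)_{|n|\le n_0}$. The probability that the tail lies in the ball tends to $1$ as $n_0\to\infty$.

(ii) By compactness, $\Hess N$ and its inverse are bounded on $\mathcal Z$. Moreover $\mathcal C$ is uniformly as close as we wish to $\mathcal C_0=\Pi\mathcal C\Pi$, where $\Pi$ projects onto $\C\oplus\ell^2(S_0)$ for a fixed finite set $S_0$. Let $S\supset S_0$ and $\tilde K=(\sum K_n,K|_S)$. By \eqref{Kcond}, $|K|_X\le6|\tilde K|_X$. Put $y=(t,w)=(g+\mathcal C_0)\tilde K$. Then $|y|_X$ is comparable to $|K|_X$. Also $(g+\mathcal C_0)K-y$ is supported outside $S$, hence orthogonal to $y$. So $y\cdot\Hess N\,K\ge c|K|_X^2$. Finally $|\sum w_n|\le C(S_0)|K|_X$. Therefore the sequence $w+(t-\sum w_n)\mathbf 1_S/|S|$ differs from $y$ in $X$ by $O(|S|^{-1/2}|K|_X)$. Normalizing this sequence gives $v$.
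\end{proof}

\section{Normal forms on cells}
In this section we put $\mathcal H=N+\varepsilon P\circ U$ into normal form on most cells of a sequence of partitions. Fix $\eta'>0$. By Corollary \ref{twist}, for large $\Gamma$ there is a compact union of tori $\mathcal Z$, with $\mu_s(\mathcal Z)\ge1-\eta'$, on which \eqref{box} holds and $\Hess N$ is invertible.

Let $\nu>0$ be a small absolute constant, and put
\[
\kappa=10^{-3},\quad\theta=\tfrac1{30},\quad b=\tfrac1{20\nu},\quad s_0=\nu^{-3},\qquad r_0=|\varepsilon|^{1/3},\quad r_{j+1}=r_j^{1+\kappa}.
\]
At level $j$ we write $r=r_j$ and
\[
M=r^{-\nu},\quad h=r^{1.1},\quad h_n=r\jp n^{-2b},\quad\delta=r^{1-\kappa/10},\quad\Theta=\log^3(1/r).
\]
Primes refer to level $j+1$. The notation $A\lesssim B$ means that $A\le r^{-C\nu}B$ with an {\em absolute} constant $C$, once $|\varepsilon|$ is small in terms of $F$, $s$ and $\mathcal Z$. We choose $\nu$ so small that these losses are absorbed by the finitely many strict inequalities between exponents below.

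A mode is {\em low} if $\jp n\le M$, in which case $h\le h_n\le r$. Otherwise it is {\em high}. The modes in
\[
S=\{n:\jp n^{-2s}\ge r^{1+3\kappa/4}\}
\]
are low and satisfy $h_n\ge r^{1+3\kappa/4}$. For a low mode, let $\ell_n$ be the largest power of $2$ not exceeding $h_n/4$. A {\em cell} of level $j$ is a set
\[
\{z:\ c_n\le I_n<c_n+\ell_n\text{ for all low }n\},\qquad c_n\in\ell_n\Z_{\ge0},
\]
that meets $\mathcal Z$. From now on $c_n$ has this meaning. Thus $c_n\le a_n^2$. The cells of level $j+1$ inside a given cell are its {\em children}. On a child, $c_n'=0$ for the modes that have just become low. To a cell we attach the complex set
\[
\mathcal A=\{I:\ |I_n-c_n|\le h_n/2\ (n\text{ low}),\quad|I_n|\le hn^{-4}\ (n\text{ high})\}.
\]
It contains the set $\mathcal A'$ of every child. It also contains the actions of all points of the cell with $|z_n|\le2a_n$ for all $n$.

A {\em Hamiltonian} on a cell is a series of monomials of momentum zero,
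\[
f=\sum_{k,q}\sum_\alpha f_{k,\alpha}(I)\,z^k\zeta_\alpha .
\]
Here $k$ is an integer vector indexed by the low modes, and $z^k=\prod(z_n^+)^{k_n^+}(z_n^-)^{k_n^-}$ with $k_n^\pm=\max(\pm k_n,0)$. The tuple $\alpha$ consists of $q$ high indices. The coefficient is symmetric in $\alpha$ and holomorphic in the low actions on the polydisc $|I_n-c_n|<e^\sigma h_n$. The terms with given $(k,q)$ form a {\em block}. Put
\[
\rho_n=e^\sigma(c_n+h_n)^{1/2},\qquad\rho=e^\sigma h^{1/2},\qquad\rho^k=\prod\rho_n^{|k_n|}.
\]
Then $|I_n|\le\rho_n^2$ on the polydisc. Writing $n\bar n$ for the pair of indices $(n,+),(n,-)$, we define
\begin{gather*}
|f|_{k,q}=\rho^k\rho^q\sup_I\Big(\sup_\alpha|f_{k,\alpha}|+\sup_\alpha|(f_{k,n\bar n\alpha})_n|_{X^*}+\sup_\alpha\|(f_{k,m\bar mn\bar n\alpha})_{m,n}\|_\B\Big),\\
\|f\|_\sigma=\Big(\sum_{k,q}|f|_{k,q}^\theta\Big)^{1/\theta}.
\end{gather*}
The three suprema in $\alpha$ are over tuples of length $q$, $q-2$ and $q-4$, and $m,n$ run over the high modes. Note that $\|\cdot\|_\sigma^\theta$ is subadditive and that $\sum|f|_{k,q}\le\|f\|_\sigma$. Inserting a pair $n\bar n$ does not change the harmonic. Hence selecting terms by their harmonic does not increase the norm, and dividing each term by a function of its harmonic and of $I$ of modulus at least $\delta$ costs at most $\delta^{-1}$.

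We use $\sigma_j=\sigma_*(1+1/\log(1/r_j))$, with $\sigma_*$ given by the next lemma. For $\tau=\sigma_j-\sigma_{j+1}$ we have $\tau^{-1}\lesssim1$ and $e^{-\tau\Theta'}\le r^{10}$.

\begin{lem}\label{init}
There are $\sigma_*\in(0,\frac14)$ and $C$ such that, on all cells of level $0$, $\|P\circ U\|_{2\sigma_*}\le C$, and the blocks of $\tilde N$ with $q\ge4$ have norm at most $Ch^2$.
\end{lem}
\begin{proof}
Apply \eqref{exp} to the three maps in Theorem \ref{second}. By compactness of $\mathcal Z$, one set $\Lambda$ and one triple $C,\sigma,\varrho$ serve at all points of $\mathcal Z$, and $\Lambda$ may be taken as large as we like without changing $\varrho$. For $\sigma_*\ll\sigma$, the sum over $k\in\Z^\Lambda$ converges. For low $n\notin\Lambda$ we have $\rho_n\le2(a_n+r^{1/2}\jp n^{-b})$. Since $s\theta>1$ and $b\theta>1$, the sum of $(2\rho_n/\varrho)^\theta$ over these modes is less than $1/4$ for large $\Lambda$ and small $\varepsilon$. So the sum over the factors with such modes is a convergent geometric series. Each high variable contributes a factor $O(h^{1/2})$.
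\end{proof}

\begin{lem}\label{restrict}
Let $f$ be a Hamiltonian on a cell. There are numbers $B_{k,q}$, independent of the child, with $\sum B_{k,q}^\theta\le2\|f\|_\sigma^\theta$, such that on every child
\[
|f|'_{k,q}\le B_{k,q}\,\big(r^{3\kappa/8-C\nu}\big)^{|k|_{S^c}}\big(2r^{0.55\kappa}\big)^q,\qquad|k|_{S^c}=\sum_{n\notin S}|k_n| .
\]
The $B_{k,q}$ with $q\ge4$ involve only blocks of $f$ with $q\ge4$.
\end{lem}
\begin{proof}
The polydiscs are nested, $\rho_n'\le\rho_n$, and $\rho'/\rho=r^{0.55\kappa}$. For a low mode $n\notin S$,
\[
(\rho_n'/\rho_n)^2\le(a_n^2+h_n')/h_n\lesssim r^{-1}(\jp n^{-2s})^{1-b/s}+r^\kappa\lesssim r^{3\kappa/4}.
\]
A mode that has just become low satisfies $\rho_n'/\rho\le r^{\kappa/2}$. Split each high index of $f$ into those that become low and those that stay high. This costs a binomial coefficient, that is, at most a factor $2$ per index. For each index that becomes low write $2r^{\kappa/2}=r^{3\kappa/8}\cdot2r^{\kappa/8}$. Define $B_{k,q}$ as the sum, over all contributions to the new block, of the old block norm times the factors $2r^{\kappa/8}$. There are at most $6M'$ such indices, and $6M'(2r^{\kappa/8})^\theta\le1/2$. This gives the bound on $\sum B_{k,q}^\theta$.
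\end{proof}

Call $\alpha$ {\em unpaired} if it contains no pair $n\bar n$. A {\em generator} is a Hamiltonian $\chi$ all of whose blocks satisfy $|k|\le\Theta$ and $q\le3$. We define $\tn\chi_\sigma$ like $\|\chi\|_\sigma$, after adding
\[
\rho^k\rho^q\sup_I\Big(\sum_{\alpha\text{ unpaired}}|\chi_{k,\alpha}|^2\Big)^{1/2}
\]
to each block norm. The Poisson bracket is $\{f,g\}=-i\sum(\partial_n^+f\,\partial_n^-g-\partial_n^-f\,\partial_n^+g)$.

\begin{lem}\label{bracket}
Let $\chi$ be a generator, and let $0<t<\sigma<\bar\sigma\le2\sigma_*$ with $(\bar\sigma-\sigma)^{-1}\lesssim1$. Then
\[
\|\{f,\chi\}\|_{\sigma-t}\lesssim(th)^{-1}\|f\|_\sigma\tn\chi_{\bar\sigma},\qquad\|f\chi\|_\sigma\lesssim\|f\|_\sigma\tn\chi_{\bar\sigma}.
\]
\end{lem}
\begin{proof}
By subadditivity it suffices to treat one block of $f$ and one block of $\chi$. For the low variables,
\[
\{Az^k,Bz^l\}=-i\sum_n\Big(k_nA\,\partial_nB-l_nB\,\partial_nA+(k_n^+l_n^--k_n^-l_n^+)\frac{AB}{I_n}\Big)z^kz^l .
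\]
The product $z^kz^l$ is a monomial in $I$ times $z^{k+l}$. When a high variable is differentiated, the {\em contracted} index is determined, up to its sign $\pm$, by conservation of momentum and the other indices. So each pair of blocks contributes to at most two blocks. Every derivative costs $h^{-1}$, and the derivatives and degrees of $f$ cost one factor $t^{-1}$. This bounds the first supremum in the block norm.

The coefficient of the result is an average over the ways of distributing its indices between $\chi$ and $f$. For the other two suprema, fix all indices except the marked pairs $n\bar n$ and, for the last supremum, $m\bar m$. Group together the distributions that differ by $n\leftrightarrow\bar n$ or $m\leftrightarrow\bar m$. It suffices to bound each group.

If no marked pair is split between $\chi$ and $f$, the contracted index does not depend on $m,n$. The term is then a scalar times an element of $X^*$ or $\B$, or a tensor product of two elements of $X^*$.

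Suppose that $n\bar n$ is split. If $\chi$ receives no other marked index, it may happen that its contracted index is the partner of its marked index for all $n$. Then $\chi$ and $f$ both contain $n\bar n$, and the two distributions related by $n\leftrightarrow\bar n$ cancel. Apart from this case, recall that $\chi$ has at most three high indices and momentum zero. So its tuple is unpaired, except for boundedly many values of $m$ or of $n$ and for $m=n$. With one marked pair we thus get an $\ell^2$ sequence times a bounded sequence. This proves the $X^*$ bound.

With two marked pairs, the exceptional rows and columns are controlled by the $X^*$ bound just proved, and the diagonal is bounded. By (M3) we may delete them. If $m\bar m$ goes to $f$, we apply (M2). If $m\bar m$ is also split, we get a Hilbert--Schmidt matrix times a matrix with bounded entries. If $m\bar m$ goes to $\chi$, then $n$ is determined by $k$ and has been deleted. The product $f\chi$ is the case without derivatives.
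\end{proof}

We now define {\em good} cells inductively. On a good cell of level $j$ we will have symplectic maps $\phi_1,\dots,\phi_j$, with $\phi_i$ depending only on the ancestor of level $i$, such that
\begin{equation}\label{ind}
\begin{gathered}
\mathcal H\circ\phi_1\circ\dots\circ\phi_j=N_j+R_j,\qquad N_j=N+N^{(0)}+\dots+N^{(j)},\\
\|N^{(i)}\|_{\sigma_i}\le r_i^{2.25},\qquad\|R_j\|_{\sigma_j}\le r_j^{2.18}.
\end{gathered}
\end{equation}
Here $N^{(i)}$ is a real function of the actions, defined on the ancestor of level $i$, and $R_j$ is real and has no terms of harmonic zero. By Lemma \ref{init}, all cells of level $0$ are good: split $\varepsilon P\circ U=N^{(0)}+R_0$ according to the harmonic.

\begin{lem}\label{avg}
On the set $\mathcal A$ of a good cell of level $j$ the following holds.
\begin{itemize}
\item[(i)] $|\partial_nN^{(j)}|\le r^{1.1}$ for all $n$, and $\|\Hess N^{(j)}\|_\B\le r^{0.04}$.
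\item[(ii)] $\Hess N_j$ is bounded in $\B$, and the numbers $\partial_nN_j-n^2$ are bounded. For $n\notin S$ they lie within $1/10$ of a common value.
\item[(iii)] Let $K$ satisfy \eqref{Kcond}. Fix the actions $I_n$, $n\notin S$, real and compatible with $\mathcal A$. Let the other actions have the law $\mu_s$ conditioned on the cell. Then
\[
{\rm Prob}\big(|K\cdot\nabla N_j|\le t\big)\lesssim t\,r^{-1-3\kappa/4},\qquad\nabla N_j=(\partial_nN_j)_n .
\]
\end{itemize}
\end{lem}
\begin{proof}
(i) Near $\mathcal A$ any four actions can be moved by a fixed small multiple of $h$. Apply Lemma \ref{actions} to the high actions, and Cauchy's estimate to the $O(M)$ low actions. The two quantities are then $\lesssim r^{2.25}/h$ and $\lesssim r^{2.25}/h^2$.

(ii) As $\varepsilon\to0$, the points with actions in $\mathcal A$ lie uniformly close, in $\ell^1_c$, to the torus of a point $z^*\in\mathcal Z$ of the ancestor of level $0$. Now use (i) at the levels $i\le j$, the fact that $\nabla\tilde N\in\Ol(X^*)$, and compactness of $\mathcal Z$. We also see that $\Hess N_j-\Hess N(z^*)$ has norm at most $c_0/2$.

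(iii) Take $v$ from Corollary \ref{twist} at $z^*$. Then $\psi=K\cdot\nabla N_j$ satisfies $\partial_v\psi\ge c_0/2$. The actions are independent truncated exponential variables. For $n\in S$ the density of $I_n$ has total variation at most $C/\min(\ell_n,\jp n^{-2s})\le Cr^{-1-3\kappa/4}$. Let $\psi_t=\max(-t,\min(t,\psi))$. Integration by parts gives
\[
\tfrac12c_0\,{\rm Prob}(|\psi|<t)\le\mathbb E\,\partial_v\psi_t\le Ct\,|v|_{\ell^1}r^{-1-3\kappa/4},
\]
and $|v|_{\ell^1}\lesssim1$.
\end{proof}

\begin{prop}\label{step}
All children of a good cell are good, except for a family whose union has relative $\mu_s$-measure at most $r^{\kappa/25}$. On a good child, $\phi_{j+1}$ is the time one map of a real generator $\chi$ with $\tn\chi_{\sigma_j}\lesssim(r')^{1.177}$.
\end{prop}
\begin{proof}
On a child, let $d_K(I)=K\cdot\nabla N_j$, evaluated with the high actions of level $j+1$ set to zero. By Lemma \ref{avg}, $|d_K-e(K)|\le C|K|_{\ell^1}$. If $|K|_{\ell^1}\le\Theta'+3$, the oscillation of $d_K$ on the polydisc of the child is $\lesssim r'$, hence less than $\delta'$.

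\smallskip\noindent{\em Blocks that are small by scaling.} Expand $R_j$ on the child. By Lemma \ref{restrict}, its norm is at most $Cr^{2.18}\le(r')^{2.177}$. We keep, without removing them, all blocks with
\[
q\ge4,\qquad\text{or}\quad|k|_{S^c}+q\ge6,\qquad\text{or}\quad|k|>\Theta' .
\]
In the norm $\|\cdot\|_{\sigma_{j+1}}$ they gain the factors $16r^{2.2\kappa}$, $r^{2.25\kappa-C\nu}$ and $r^{10}$, respectively. So their total norm is at most $Cr^{2.18+2.2\kappa}$.

\smallskip\noindent{\em Resonant blocks.} Consider one of the remaining blocks. The momentum and the energy of $k$ are $\lesssim1$. Let $\alpha$ be unpaired, with modes $n_1,\dots,n_q$, and let $\pm p$ be its momentum. Its energy is, up to sign, one of
\[
\sum n_i^2,\qquad p(2n_1-p)\ \text{ with }p\ne0,\qquad p^2-2(n_1-p)(n_2-p)\ \text{ with }n_1,n_2\ne p .
\]
These correspond to equal signs, to the signs $(+,-)$, and to the signs $(+,+,-)$. The tuples that contain a pair give at most two harmonics. Hence all but $\lesssim1$ of the harmonics $K$ of the block satisfy $|d_K|\ge1$ on every child, and
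\begin{equation}\label{HS}
\sum_{\alpha\text{ unpaired}}\max(|d_K|,\delta')^{-2}\lesssim(\delta')^{-2}.
\end{equation}
Call the block {\em resonant} on the child if $|d_K(c')|<2\delta'$ for one of its harmonics $K\ne0$.

Suppose that $K\ne0$ violates \eqref{Kcond}. Then $K$ is supported outside $S$, $|K|_{\ell^1}\le5$, and $\sum K_n=\sum nK_n=0$. So $K=e_{n_1}+e_{n_2}-e_{n_3}-e_{n_4}$ without cancellation, and $|e(K)|=2|n_1-n_3||n_1-n_4|\ge2$. By Lemma \ref{avg}(ii), $|d_K(c')|\ge1$.

For the other harmonics, fix the intervals of the child for the modes outside $S$, and apply Lemma \ref{avg}(iii) with $t=3\delta'$. The children on which the block is resonant have relative measure
\[
\lesssim\delta'r^{-1-3\kappa/4}\le r^{0.149\kappa}.
\]
The majorants $B_{k,q}$ of Lemma \ref{restrict} do not depend on the child. By Markov's inequality, outside a family of children of relative measure $r^{\kappa/25}$,
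\[
\sum_{\text{resonant blocks}}B_{k,q}^\theta\le r^{\kappa/10}\|R_j\|_{\sigma_j}^\theta .
\]
We declare these children good. Since $\theta=1/30$, on a good child the resonant blocks have total norm at most $r^{2.18+3\kappa}$. We keep them too. Thus $R_j=R^{\rm k}+R^{\rm f}$, where the kept part satisfies
\begin{equation}\label{kept}
\|R^{\rm k}\|_{\sigma_{j+1}}\le Cr^{0.02\kappa}(r')^{2.18}.
\end{equation}

\smallskip\noindent{\em The homological equation.} On the terms of $R^{\rm f}$ we have $|d_K|\ge\delta'$. Put $\chi_{k,\alpha}=iR^{\rm f}_{k,\alpha}/d_K$. This is a real generator, and \eqref{HS} gives $\tn\chi_{\sigma_j}\lesssim(r')^{2.177}/\delta'\le(r')^{1.177}$.

Split $N_j=N^{[0]}+N^{[2]}+N^{[\ge4]}$ according to the number $q$ of high variables. A function $G$ of the actions multiplies a term of harmonic $K$ by $iK\cdot\nabla G$ under the bracket. Therefore $\{N_j,\chi\}=-R^{\rm f}+W$, where
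\[
W=i\sum_{k,q}\Big(\sum_{m\text{ low}}k_m\partial_mN^{[2]}\Big)\chi^{(k,q)}+\{N^{[\ge4]},\chi\}
\]
and $\chi^{(k,q)}$ denotes a block of $\chi$. The function $\partial_mN^{[2]}=\sum_{n\text{ high}}(\partial_m\partial_nN_j)I_n$ has norm $\lesssim h'$, by Lemma \ref{avg}(ii). By Lemma \ref{init}, \eqref{ind} and repeated use of Lemma \ref{restrict}, $\|N^{[\ge4]}\|_{\sigma_j}\le C^{j+1}(h')^2\lesssim(h')^2$. So Lemma \ref{bracket} gives
\[
\|W\|_{\sigma_j-2\tau/3}\lesssim h'\tn\chi_{\sigma_j}\lesssim(r')^{2.277}.
\]
Note that $W$ has no terms of harmonic zero.

\smallskip\noindent{\em The new Hamiltonian.} The flow of $\chi$ exists by Lemma \ref{flow} below. With ${\rm ad}\,f=\{f,\chi\}$,
\[
(N_j+R_j)\circ\phi_{j+1}=N_j+R^{\rm k}+W+Q,\qquad Q=\sum_{p\ge1}\Big(\frac{{\rm ad}^pR_j}{p!}+\frac{{\rm ad}^p(W-R^{\rm f})}{(p+1)!}\Big).
\]
Apply Lemma \ref{bracket} $p$ times with $t=\tau/3p$. Since $\tn\chi/h'\lesssim(r')^{0.077}$, the series converges geometrically and $\|Q\|_{\sigma_{j+1}}\lesssim(r')^{2.254}$. Let $N^{(j+1)}$ be the part of $Q$ of harmonic zero, and let $R_{j+1}=R^{\rm k}+W+Q-N^{(j+1)}$. Together with \eqref{kept}, this proves \eqref{ind} at level $j+1$.
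\end{proof}

\section{Proofs of the main results}
In this section we compose the maps $\phi_j$ and prove Theorem \ref{main} and its corollaries. For a cell of level $j$, let $\mathcal D_j(\sigma)$ be the complex domain
\[
|z_n^\pm|<\rho_n,\quad|I_n-c_n|<e^\sigma h_n\quad(n\text{ low}),\qquad\sum_{n\text{ high},\,\pm}|z_n^\pm|<\rho ,
\]
in which the low actions are treated as {\em independent} variables. On increments we use the norm $|\cdot|_j$, defined as the largest of $|z_n^\pm|/\rho_n$, $|I_n|/h_n$ and $\sum_{\rm high}|z_n^\pm|/\rho$, with the weights at $\sigma=0$. Forgetting the new actions maps $\mathcal D_{j+1}(\sigma)$ into $\mathcal D_j(\sigma)$, and $|\cdot|_j\le|\cdot|_{j+1}$. A Hamiltonian vector field lifts to $\mathcal D_j$ by adding the equations $\dot I_n=\{I_n,\chi\}$.

\begin{lem}\label{flow}
Let $\chi$ be the generator on a good cell of level $j\ge1$, and let $r=r_j$.
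\begin{itemize}
\item[(i)] The lifted time one map $\phi_j$ sends $\mathcal D_j(\sigma_j)$ holomorphically into $\mathcal D_j(\sigma_{j-1})$. It moves points by at most $r^{0.07}$ in $|\cdot|_j$, and moves each low action by at most $r^{1.17}$.
\item[(ii)] At real points with actions in $\mathcal A$ and $|z_n|\le2a_n$ for all $n$, one has $|\{z_n,\chi\}|\le r^{0.07}a_n$.
\item[(iii)] Let $E$ be a compact set of real points of the cell with $|z_n|\le\frac32a_n$ for all $n$. Then $\mu_s(\phi_j(E))\ge\exp(-r^{0.07})\mu_s(E)$.
\end{itemize}
\end{lem}
\begin{proof}
(i) We have $|\{I_n,\chi\}|\le\Theta\|\chi\|$. By Cauchy's estimates, the lifted field is $\lesssim\|\chi\|/h$ in $|\cdot|_j$. For the high components, note that the differentiated index is determined by the other indices. Since $\|\chi\|/h\lesssim r^{0.077}$ is much smaller than $\sigma_{j-1}-\sigma_j$, the claim follows.

(ii) If the derivative falls on a coefficient, we get a term $\lesssim|z_n|\,\|\chi\|/h$. Otherwise, for $n\ne0$, conservation of momentum shows that the remaining monomial has a factor whose mode $l$ satisfies $|l|\ge|n|/(\Theta+3)$. Then $|z_l|\lesssim a_n$, and removing the weights of these two factors costs at most $1/h$. The case $n=0$ is immediate.

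(iii) We first bound $\{\sum\jp n^{2s}I_n,\chi\}$ term by term, at the points considered in (ii). List the modes of a harmonic $K$ with multiplicity, as $|n_1|\ge|n_2|\ge\dots$, and pad the list with zeros. If $n_1=0$ the term is harmless. Otherwise $|n_2|\ge|n_1|/(\Theta+3)$. By the mean value theorem,
\[
\Big|\sum K_n\jp n^{2s}\Big|\lesssim\jp{n_1}^{2s-2}\big(|e(K)|+\jp{n_3}^2\big).
\]
Since $|e(K)|\lesssim|d_K|+1$ and $|d_K|\ge\delta$, the coefficient of the bracket is
\[
\lesssim\delta^{-1}\jp{n_1}^{2s-2}\jp{n_3}^2|R^{\rm f}_{k,\alpha}| .
\]
The factors with modes $n_1,n_2$ have product $\lesssim\jp{n_1}^{-2s}\log^2(1+\jp{n_1})$, and removing their weights costs at most $1/h$. The factor $\jp{n_3}^2$ is at most $M^2$, or else it is absorbed by $\sum_{\rm high}\jp n^2a_n\ll h^{1/2}$. Given the signs and the other factors, $n_1$ determines $n_2$. As $\sum\jp n^{-2}\log^2(1+\jp n)<\infty$, the whole sum is $\lesssim\|R^{\rm f}\|/(\delta h)\lesssim r^{0.077}$.

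Now set the variables with $|n|>n_0$ equal to zero in $\chi$. The resulting flow acts on finitely many modes, preserves Lebesgue measure, and changes the logarithm of the Gaussian density by at most $r^{0.07}$. So (iii) holds for this flow. As $n_0\to\infty$, the truncated maps converge to $\phi_j$ uniformly on $E$. Every neighborhood of the compact set $\phi_j(E)$ eventually contains the truncated images, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
{\em The set of tori.} Remove from $\mathcal Z$ all points that lie, at some level, in a cell that is not good. Remove also those for which, at some level $j$, a low action is within $r_j^{1.16}$ of a positive multiple of $\ell_n$. The first set has measure at most $\sum r_j^{\kappa/25}$, by Proposition \ref{step}. For an exponential variable, the second event has probability at most $4r_j^{1.16}/\ell_n$ for each $j$ and $n$. So the second set has measure at most $\sum r_j^{0.05}$. Both bounds tend to $0$ with $\varepsilon$. Let $Y_0$ be the remaining union of tori. On $Y_0$ the cell of each level is locally constant.

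By Lemma \ref{avg}(i), the limits $\omega_n=\lim\partial_nN_j$ exist on $Y_0$, and $|\omega_n-\partial_nN_j|\le\sum_{i>j}r_i^{1.1}\lesssim r_j^{1.1}$. Fix a finitely supported integer vector $K\ne0$. For large $j$ it is supported in $S$. By Lemma \ref{avg}(iii), the subset of $Y_0$ where $K\cdot\omega=0$ has measure $\lesssim|K|_{\ell^1}r_j^{0.1-3\kappa/4}$. So this subset is null. Hence, for small $\varepsilon$, we can choose a compact union of tori $Y\subset Y_0$ with $\mu_s(Y)\ge1-2\eta'$ on which (iii) holds.

\smallskip\noindent{\em The limit map.} For $z\in Y$ let $\Psi_j(z)=\phi_1\circ\dots\circ\phi_j(z)$, using the cells that contain $z$. By Lemma \ref{flow}(i) and $\sum_{l\ge i}r_l^{1.17}<r_i^{1.16}$, the point $\phi_i\circ\dots\circ\phi_j(z)$ lies in the same cell of level $i$ as $z$. By Lemma \ref{flow}(ii),
\begin{equation}\label{close}
|\Psi_j(z)_n-z_n|\le\sum_ir_i^{0.07}a_n\le|\varepsilon|^{1/50}a_n .
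\end{equation}
On each cell, $\Psi_j$ extends holomorphically to $\mathcal D_j(\sigma_*)$, with values in a bounded subset of $\ell^1_c$. The real points in question lie at a fixed distance from the boundary. By Cauchy's estimate,
\begin{equation}\label{lip}
|d\Psi_j[w]|_{\ell^1}\le C|w|_j
\end{equation}
near these points, with $C$ independent of $j$. Hence $|\Psi_{j+1}-\Psi_j|_{\ell^1}\le Cr_{j+1}^{0.07}$, and $\Psi_j$ converges uniformly on $Y$ to a continuous map $\Psi$. By \eqref{close}, the convergence also holds in $H^{s-1}$.

The point $\Psi(z)$ determines the cell of level $1$ that contains $z$, and hence $\phi_1$. Then $\phi_1^{-1}\Psi(z)$ determines the cell of level $2$, and so on. Moreover $\phi_j^{-1}\circ\dots\circ\phi_1^{-1}\Psi(z)\to z$. So $\Psi$ is injective, and the same argument applies to each $\Psi_j$. Applying Lemma \ref{flow}(iii) cell by cell gives $\mu_s(\Psi_j(Y))\ge\exp(-\sum r_i^{0.07})\mu_s(Y)$. Since $\Psi(Y)$ is compact and the convergence is uniform, $\mu_s(\Psi(Y))\ge1-3\eta'$ for small $\varepsilon$.

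Put $\Psi_\varepsilon=U\circ\Psi$. By Lemma \ref{ramer}, (i) holds if $\eta'$ was chosen small enough in terms of $\eta$. Item (iv) follows from \eqref{close}, because $\Phi\circ U$ preserves the actions.

\smallskip\noindent{\em The conjugacy.} Let $z\in Y$ and $z(t)=(e^{-i\omega_nt}z_n)_n$. Write $X_G$ for the Hamiltonian vector field of $G$. Then $\dot z=X_{N_j+R_j}(z)+w_j$, where $w_j$ consists of $-X_{R_j}$ and of the rotation with frequencies $\omega_n-\partial_nN_j$. By \eqref{ind} and the bound on these frequencies, $|w_j|_j\le r_j$.

By conservation of momentum, the flows of the generators are also smooth in the space $\sum\jp n^2|z_n|<\infty$. This space contains $Y$, and $\mathcal H$ is smooth on it. Since the flows are symplectic, \eqref{ind} gives $d\Psi_j\,X_{N_j+R_j}=X_{\mathcal H}\circ\Psi_j$. By \eqref{lip}, the curve $\Psi_j(z(t))$ solves the Hamiltonian equations of $\mathcal H$ up to an error $O(r_j)$ in $\ell^1$. We pass to the limit in the integrated equation for each component. Thus $\Psi(z(t))$ is an exact solution, and it is continuous in $H^{s-1}$. By (B1), $U$ maps it to a solution of \eqref{nls}. This proves (ii).
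\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Solutions of \eqref{nls} are unique in $C(\R,H^{s-1})$. For $u(0)\in\Psi_\varepsilon(Y)$, the solution is therefore the image of a rationally independent linear flow on $\mathbb T^\Z$ under a continuous injective map. It is almost periodic, and it is dense in the image by Kronecker's theorem. Since $\eta$ is arbitrary, the first claim follows. The second follows because non-empty open sets have positive measure.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
By (iv), at all times $I_n(u(t))^{1/2}$ lies within $|\varepsilon|^{1/50}a_n$ of the constant $|z_n|\le a_n$.
\end{proof}

\end{document}
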